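\documentclass[11pt,reqno]{amsart}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\zz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\renewcommand{\O}{\mathcal O}
\newcommand{\sh}{\mathsf h}
\newcommand{\sd}{\mathsf d}
\newcommand{\dens}{\mathsf s}
\newcommand{\hv}{h^\vee}
\newcommand{\del}{\partial}
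\newcommand{\vac}{|0\rangle}
\newcommand{\Qb}{\overline Q}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Jet}{Jet}

\begin{document}
\title{Twisted periods and quantum Drinfeld--Sokolov hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a nilpotent element of a simple Lie algebra $\g$. Each non-nilpotent cyclic or quasi-cyclic element $f+E$ defines a generalized Drinfeld--Sokolov hierarchy in the classical W-algebra of $(\g,f)$. We prove that all these hierarchies can be quantized: their Hamiltonians are the classical limits of commuting local integrals of motion in $\W^k(\g,f)$, which depend rationally on the level $k$. For principal $f$ this is due to Feigin and Frenkel. Our result applies to every nonzero nilpotent orbit of every simple Lie algebra, except the seven which are already left out by the classical theory.

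The integrals come from universal classes defined modulo a covariant derivative $\del_z-\nu\varphi$, in which the connection $\varphi$ is an independent field. There is one such class for each twisted period of $\g$ with parameter $\nu$. When $\nu$ is tuned to the level, the class has a residue, and this residue is the integral of motion.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview}
The subject of this paper is the quantum integrability of the affine W-algebras $\W^k(\g,f)$. Recall that if $\mathcal V$ is a vertex algebra with translation operator $T$, then $\mathcal V/T\mathcal V$ is a Lie algebra under $[\int A,\int B]=\int A_{(0)}B$. A family of \emph{local integrals of motion} is an abelian subalgebra of it.

\subsection{}
Consider first the case in which $f$ is a principal nilpotent element of the simple Lie algebra $\g$. The classical W-algebra then carries the $\g$-KdV hierarchy of Drinfeld and Sokolov \cite{DS}. Feigin and Frenkel showed that its Hamiltonians deform to commuting integrals of motion at generic level \cite{FFIoM}. They describe these Hamiltonians as the integrals of motion of affine Toda theory, and their proof rests on the fact that the screening operators obey the Serre relations of a quantum affine algebra.

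The classical half of this picture has been extended to other nilpotent elements in a long series of works, among them \cite{dGHM,DF,DKV}. By the theorem of De Sole, Jibladze, Kac and Valeri \cite{DJKV}, it now covers all nonzero nilpotent orbits except seven. The quantum W-algebras are likewise defined for every $f$ \cite{KRW,KW}. The problem is to show that the generalized hierarchies survive quantization. As far as we know, there has been no general result beyond the principal case.

\subsection{}\label{sec: main}
Let us state the result. Normalize the invariant form $(\cdot|\cdot)$ so that long roots have square length $2$, and let $\hv$ be the dual Coxeter number. Let $(e,2\sh,f)$ be an $\mathfrak{sl}_2$-triple (we allow the zero triple), and let $\g=\bigoplus_{i\in\frac12\ZZ}\g_i$ be the grading by $\ad\sh$. We call an element $E\in\g_{m-1}$, with $m\geq1$, \emph{admissible} if
\begin{enumerate}[(a)]
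\item $[\g_{\geq1},E]=0$, and the centralizer of $E$ in $\g_{1/2}$ is coisotropic for the symplectic form $(f|[u,v])$;
\item the element $\Lambda:=f+E$ is not nilpotent.
\end{enumerate}
The element $E$ of any \emph{integrable triple} in the sense of \cite{DJKV} is admissible. Let $\Lambda_s$ be the semisimple part of $\Lambda$, let $\kk$ be the centralizer of $\Lambda_s$ and let $\zz$ be the centre of $\kk$. Set
\[ \zz_n:=\zz\cap\bigoplus_{i\in-n+m\ZZ}\g_i,\qquad n\in\tfrac12\ZZ_{>0}. \]
The Drinfeld--Sokolov hierarchy of $(f,E)$ has a Hamiltonian $\bar I_{n,a}$, with density of conformal weight $n+1$, for each $a\in\zz_n$. (The definition is recalled in \S\ref{sec: DS}.)

Let $\KK$ be the ring of rational functions of $k$ which are regular at $k=\infty$. The algebras $\W^k(\g,f)$ have a form $\W$ over $\KK$, with derivation $\del=kT$, whose reduction at $k=\infty$ is the classical W-algebra (\S\ref{sec: cl}).

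\begin{thm}\label{main}
Let $E$ be admissible. There are elements $I_{n,a}\in\W/\del\W$ of conformal weight $n+1$, for $n\in\frac12\ZZ_{>0}$ and $a\in\zz_n$, such that
\[ [I_{n,a},I_{n',a'}]=0\qquad\text{and}\qquad I_{n,a}\big|_{k=\infty}=\bar I_{n,a} \]
for all $n,a,n',a'$.
\end{thm}

It is proved in \cite{DJKV} that an integrable triple exists, and that its Hamiltonians span an infinite-dimensional space, for every nonzero nilpotent $f$ outside one orbit in $G_2$, one in $F_4$ and five in $E_8$. So we obtain the following.

\begin{cor}\label{allk}
Let $f\neq0$ lie outside these seven orbits. For every $k\in\CC$, the integrals of Theorem \ref{main} (or their limits, at special values of $k$) span an infinite-dimensional abelian subalgebra of $\W^k(\g,f)/T\W^k(\g,f)$.
\end{cor}

\subsection{}
The proof starts from an idea in Young's work on conformal affine Toda theory \cite{Young}. There the central current is kept as a field, and it serves as an affine connection. An integral of motion of spin $j$ becomes a universal class, defined modulo a covariant derivative which involves this field with coefficient $j/h$, where $h$ is the Coxeter number. Only afterwards is the field given a value. Doing so sends the universal class to a class in a twisted de Rham cohomology of the punctured sphere.

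We take the same two steps with non-abelian quantum currents. In \S\ref{sec: univ} we define a differential graded vertex algebra generated by a Lax matrix $b(z)$, a ghost $c(z)$ and a connection $\varphi(z)$. We look for cocycles modulo translates and modulo the image of
\[ D:=\del_z-\nu\varphi(z). \]
In contrast with \cite{Young}, the coefficient $\nu$ is a free parameter, and the cocycles are infinite series.

Their leading terms are governed by a well-known equation. Let $\h$ be a Cartan subalgebra, identified with its dual. For $b\in\h$ regular and $u,v\in\h$, put
\begin{equation}\label{circ}
u\circ v:=\sum_{\alpha>0}\frac{\alpha(u)\alpha(v)}{\alpha(b)}\,\alpha .
\end{equation}
A function $P$ of $b$ is a \emph{twisted period} with parameter $\nu$ \cite{Dub} if
\begin{equation}\label{tp}
\del_u\nabla P=\nu\,u\circ\nabla P\qquad\text{for all }u\in\h.
\end{equation}
The local result of the paper is as follows. (See Theorem \ref{exist} for the precise statement.)

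\begin{thm}
Let $P$ be an invariant function on the formal neighbourhood of $\Lambda$ in $\g$ which comes from a twisted period. Then $P(b(z))$ is the leading term of a unique cocycle.
\end{thm}

We then evaluate, roughly speaking, at $b(z)=J/z+E$ and $\varphi(z)=k/z$, where $J$ is the affine current. The result is a twisted one-form on $\CC^\times$ with values in the BRST complex of the W-algebra. Its part of conformal weight $n+1$ is a multiple of $dz/z$ precisely when
\begin{equation}\label{nu}
\nu=\nu_n:=\frac{n}{\hv-m(k+\hv)},
\end{equation}
and $I_{n,a}$ is the coefficient. As a by-product we find the derivative-free part of $I_{n,a}$ exactly in $k$ (Proposition \ref{symbol}).

It matters that $\varphi$ is a free field until the last step. We invert $\varphi$ to show that the obstructions vanish, we use $\varphi'$ to remove the poles this creates, and we eliminate $\varphi$ to prove commutativity.

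\subsection{}
Several other ideas are borrowed. The view of soliton hierarchies as affine Gaudin models with Lax matrix $J/z+E$ is due to Feigin and Frenkel \cite{FFsol}. Lacroix, Vicedo and Young proposed that the local Hamiltonians of affine Gaudin models have densities defined modulo twisted derivatives, with $\nu\hv$ an exponent \cite{LVY,LVY2}. The ghost-free part of our one-point vertex algebra appears in \cite{FY}. There it was observed, for the quartic density of $\mathfrak{sl}_2$, that invariance up to twisted derivatives implies commutativity. The loop expansion of our differential was suggested by that of the supercharge of holomorphically twisted gauge theory \cite{BGKWWY}. Polynomial twisted periods were classified, for equal parameters, in \cite{FS}, and they have recently been related to singular vectors of affine vertex algebras \cite{AY}. The proofs below do not use the results of these papers.

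\subsection{}
The plan is the following.

In \S\ref{sec: W} we recall the W-algebras and the classical Hamiltonians, and we complete the BRST complex. In \S\ref{sec: univ} we define the universal complex and compute its differential to one loop.

In \S\ref{sec: cartan} we restrict to a Cartan subalgebra and prove that cocycles are determined by their leading terms. In \S\ref{sec: exist} we prove that they exist.

In \S\ref{sec: iom} we take residues, and prove Theorem \ref{main} and Corollary \ref{allk}.

\section{W-algebras and their classical limits}\label{sec: W}
We begin with the objects which appear in Theorem \ref{main}. Our integrals will first arise as infinite series, so we also need to know that such series define elements of the W-algebra.

\subsection{Symbols}
Every vertex superalgebra in which we compute is freely generated by fields $\Psi$ whose $\lambda$-brackets are linear combinations of the generators, $1$ and $\lambda$. Write
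\[ \Psi_+(x)=\sum_{i\geq0}\Psi_{(-i-1)}x^i,\qquad \Psi_-(x)=\sum_{i\geq0}\Psi_{(i)}x^{-i-1}. \]
Symmetrization in the creation operators identifies the vertex algebra, as a vector space, with the differential polynomials in the generators. Here $\del_x^i\Psi$ corresponds to $i!\,\Psi_{(-i-1)}$, and $\del_x$ to $T$. We always make this identification, so a product written without modes is a symmetrized product. The \emph{$x$-degree} of a monomial is its number of $x$-derivatives. By a \emph{differential operator} we mean one of finite order in the partial derivatives with respect to the variables $\del_x^i\Psi$, with polynomial coefficients.

\begin{lem}\label{bidiff}
One has $A_{(0)}B=\sum_{i\geq0}M_i(A,B)$, where $M_i$ is a bidifferential operator raising the $x$-degree by $i$. The term $M_0$ comes from single commutators.
\end{lem}
\begin{proof}
Let $\eta,\eta'$ be even linear combinations of creation operators, with Grassmann coefficients. The symbol $e^\eta$ corresponds to the state $e^\eta\vac$, whose field is $e^{\eta_+(x)}e^{\eta_-(x)}$. Apply this field to $e^{\eta'}\vac$ and use the Baker--Campbell--Hausdorff formula. The symbol of the result is $e^{\eta_+(x)+\eta'}$ times a series in which the terms with $s$ commutators have degree at most $2s$ in $(\eta,\eta')$. These terms define a bidifferential operator of order at most $2s$. They contribute to the zeroth product only if $s\geq1$, and then they raise the $x$-degree by at least $s-1$.
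\end{proof}

Hence the zeroth product extends to formal power series about any point, and all identities between such operators persist. (Compare the localization in \cite{AKM}.)

\subsection{The BRST complex}
We follow \cite{KRW,KW}, up to the sign of $f$. The vertex algebra $C$ is generated by
\begin{itemize}
\item a $\g$-valued field $J$, whose components $J_u=(u|J)$ obey $[J_u{}_\lambda J_v]=J_{[u,v]}+\lambda k(u|v)$;
\item an odd $\g_{>0}$-valued field $\gamma$, of ghost number $1$, and its conjugate fields $\psi_u$, $u\in\g_{>0}$, of ghost number $-1$;
\item an even $\g_{1/2}$-valued field $\phi$, whose components $\Phi_u=(u|[\phi,f])$ obey $[\Phi_u{}_\lambda\Phi_v]=-(f|[u,v])$ for $u,v\in\g_{1/2}$.
\end{itemize}
Its differential $\sd$ is the zero mode of a state, and
\begin{equation}\label{brst}
\sd J=[\gamma,J]-kT\gamma,\quad \sd\gamma=\tfrac12[\gamma,\gamma],\quad \sd\phi=\gamma_{1/2},\quad \sd\psi_u=\widehat J_u-(f|u)-\Phi_u .
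\end{equation}
Here $\widehat J_u$ is $J_u$ plus a term bilinear in $\gamma$ and $\psi$. The differential preserves the conformal weight, whose grading operator we call $L$. The components of $J$ and $\gamma$ in $\g_i$ have weights $1+i$ and $i$, the field $\phi$ has weight $\frac12$, and $\psi_u$ has the weight of $J_u$.

The fields $\widehat J_u$ with $u\in\g_{\leq0}$, together with $\phi$ and $\gamma$, freely generate a subalgebra $C_-$ stable under $\sd$. They have positive weights, and $\W^k(\g,f)=H^0(C)=H^0(C_-)$ \cite[Theorem 4.1]{KW}.

\subsection{Classical limit and completion}\label{sec: cl}
Set $q:=J-f$ and $\del:=kT$. From now on $C$ denotes the $\KK$-module of polynomials in $q,\phi,\gamma,\psi$ and their $\del$-derivatives, and $C_-$ denotes its intersection with the subalgebra above. Both are closed under $\sd$ and the zeroth product. Passing from $T$ to $\del$ amounts to rescaling $x$, after which $1/k$ is the Planck constant. So at $k=\infty$ we get the classical BRST complex at level one, and the zeroth product becomes the Poisson bracket. Put $\W:=H^0(C_-)$.

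By \emph{restriction to the slice} we mean setting $\gamma=\psi=\phi=0$ and taking $q$ in the centralizer $\g^e$. At $k=\infty$ it identifies the classical W-algebra with the differential polynomials in $q\in\g^e$. It also kills the coboundaries at $k=\infty$, since it kills $\psi_u$ and $\sd\psi_u$.

Let $\widehat C$ consist of all formal power series in the same variables. By Lemma \ref{bidiff}, $\widehat C/\del\widehat C$ is a differential graded Lie algebra.

\begin{lem}\label{complete}
In each conformal weight $\Delta>1$, the map $\W/\del\W\to H^0(\widehat C/\del\widehat C)$ is bijective.
\end{lem}
\begin{proof}
Work in a fixed weight. Filter first by $x$-degree, and then each graded piece by polynomial degree. These filtrations are complete on $\widehat C$ and finite on $C_-$. The leading part of $\sd$ is the linear derivation
\[ q\mapsto[\gamma,f],\qquad \gamma\mapsto0,\qquad \phi\mapsto\gamma_{1/2},\qquad \psi_u\mapsto q_u-\Phi_u . \]
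The associated graded of $C_-$ is generated by $\phi$, $\gamma$ and the $q_u$ with $u\in\g_{\leq0}$. That of $\widehat C$ has the further generators $\psi_u$ and $q_u-\Phi_u$, for $u\in\g_{>0}$, and these form acyclic pairs. So $C_-\to\widehat C$ is a quasi-isomorphism.

The map $\gamma\mapsto([\gamma,f]_{\geq0},\gamma_{1/2})$ from $\g_{>0}$ to $\g_{\geq0}\oplus\g_{1/2}$ is injective, and its image has complement $\g^e$. Hence the cohomology lies in ghost number zero. The operator $\del$ is injective in weight $\Delta-1$, and the long exact sequence gives the result.
\end{proof}

\subsection{The classical Hamiltonians}\label{sec: DS}
Let $q$ be an arbitrary $\g$-valued field. The operator $\ad\Lambda$ is invertible on $\kk^\perp$. So there are unique formal series $Y\in\kk^\perp$ and $\kappa\in\kk$ in $q$ and its derivatives, without constant term, such that
\[ e^{\ad Y}(\del+\Lambda+q)=\del+\Lambda+\kappa . \]
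For $a\in\zz$ define
\[ H_a:=\int(a|\Lambda+\kappa). \]
The Hamiltonian $\bar I_{n,a}$, for $a\in\zz_n$, is the part of weight $n+1$ in the restriction of $H_a$ to $q\in\g^e$.

The usual definition \cite{DKV,DJKV} is in terms of the operator $\del+f+zE+q$ and the loop algebra $\g((z^{-1}))$, graded with $z$ in degree $-m$. It becomes ours on setting $z=1$, because the terms of degree $n$ in $\kappa$ are exactly those of weight $n+1$.

\begin{lem}\label{gauge}
$H_a$ is invariant under $\delta q=[c,\Lambda+q]-\del c$, for any $\g$-valued field $c$.
\end{lem}
\begin{proof}
We have $\delta\kappa=[c',\Lambda+\kappa]-\del c'$, where $c'=e^{\ad Y}c+(\delta e^Y)e^{-Y}$. Since $a$ commutes with $\Lambda+\kappa\in\kk$, this gives $\delta(a|\kappa)=-\del(a|c')$.
\end{proof}

\section{The universal complex}\label{sec: univ}
We now set $f$ and $E$ aside and define a complex which depends only on $\g$. It has a one-point version, used to construct the integrals, and a two-point version, used to show that they commute.

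\subsection{The vertex algebra $\C$}
Let $R=\CC[\varphi(z),\varphi'(z),\dots]$. Let $\C$ be the vertex superalgebra over $R$ freely generated by the components of an even $\g$-valued field $b(z)$, an odd $\g$-valued field $c(z)$ of ghost number $1$, and all their $z$-derivatives. The brackets are
\begin{equation}\label{ope}
\begin{aligned}
{}[b_u(z')_\lambda b_v(z'')]&=-\frac{b_{[u,v]}(z')-b_{[u,v]}(z'')}{z'-z''}-\lambda(u|v)\frac{\varphi(z')-\varphi(z'')}{z'-z''},\\
[b_u(z')_\lambda c_v(z'')]&=-\frac{c_{[u,v]}(z')-c_{[u,v]}(z'')}{z'-z''},\qquad [c_u(z')_\lambda c_v(z'')]=0,
\end{aligned}
\end{equation}
where both sides are Taylor expanded about $z'=z''=z$. The elements of $R$ are scalars; in particular $T\varphi=0$. The operator $\del_z$ is a derivation of $\C$.

The two-point version has a second copy of the generators and of $\varphi$, at a point $w$, and we adjoin $(z-w)^{-1}$ to $R$. In \eqref{ope}, each of $z',z''$ may then be expanded about either $z$ or $w$. Until the end of \S\ref{sec: cartan}, statements apply to both versions unless we say otherwise.

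\subsection{The differential}
\begin{prop}\label{Qprop}
There is an odd $R$-linear derivation $Q$ of $\C$, commuting with the derivatives in the points, such that $Q^2=0$ and, at each point,
\begin{equation}\label{Qdef}
Qb=[c,b]-\varphi\,\del_xc,\qquad Qc=\tfrac12[c,c].
\end{equation}
\end{prop}
\begin{proof}
Take commuting affine currents $J^1,\dots,J^N$, with levels $k_s$ and translation operators $T^s$, and take distinct points $t_s\in\CC$. The derivation
\[ \Gamma^{sr}:=(J^s|J^r)_{(0)}-k_rT^s-k_sT^r \]
sends $J^r$ to $-[J^s,J^r]+k_rTJ^s-k_sTJ^r$. So it kills $J^s+J^r$, and therefore it commutes with $\Gamma^{st}+\Gamma^{rt}$. It follows as usual that the Gaudin Hamiltonians $\mathcal H_s:=\sum_{r\neq s}\Gamma^{sr}/(t_s-t_r)$ commute.

Introduce an odd parameter $\theta_s$ for each $s$ with $k_s=0$, and put $\theta_s=0$ for the other $s$. The fields
\[ b(z)=\sum_s\frac{J^s}{z-t_s},\qquad c(z)=\sum_s\frac{\theta_sJ^s}{z-t_s},\qquad \varphi(z)=\sum_s\frac{k_s}{z-t_s} \]
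obey \eqref{ope}. The odd derivation $\sum_s\theta_s\mathcal H_s$ squares to zero. By partial fractions, it sends $b(z)$ and $c(z)$ to
\[ \sum_{r\neq s}\theta_s\frac{[J^s,J^r]-k_rTJ^s}{(z-t_s)(z-t_r)}
\qquad\text{and}\qquad
\frac12\sum_{r\neq s}\frac{\theta_s\theta_r[J^s,J^r]}{(z-t_s)(z-t_r)}. \]
This is \eqref{Qdef}, because the symmetrized product $[J^s,J^s]$ is zero.

Finitely many Taylor coefficients at $z$ and $w$ of a rational function with simple poles can be prescribed at will. Looking at symbols, we see that these realizations are jointly faithful. So $\C$ embeds in their product. The derivation just constructed maps the generators of $\C$ into $\C$, and hence it preserves $\C$.
\end{proof}

\subsection{The one-loop term}
Write $Q=\sum_{i\geq0}Q_i$, where $Q_i$ lowers the degree in $b$ by $i$. Define the \emph{$z$-degree} of a monomial to be its number of $z$-derivatives plus its number of factors $\varphi^{(l)}$. The homogeneity of \eqref{ope} and \eqref{Qdef} shows that $Q_i$ raises the $x$-degree by $i$. In the one-point version it also raises the $z$-degree by $i$. We use subscripts $x$ and $z$ for derivatives.

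\begin{lem}\label{oneloop}
Each $Q_i$ is a differential operator. The operator $Q_0$ is the derivation $b\mapsto[c,b]$, $c\mapsto\frac12[c,c]$. The operator $Q_1$ is the sum of the derivation $b\mapsto-\varphi c_x$, $c\mapsto0$ and an operator $\frac12\sum B(\Psi,\Psi')\,\del_\Psi\del_{\Psi'}$, summed over ordered pairs of variables, with the following properties.
\begin{enumerate}[(i)]
\item Suppose $\Psi$ is $b_u$ or $c_u$ at one of the points, or a derivative of these. Then every term of $B(\Psi,\Psi')$ contains the bracket of $u$ with a field at that same point.
\item At a single point, $B(b_u,b_v)=([u,b_x]\,|\,[v,c_z])-([u,c_x]\,|\,[v,b_z])$.
\end{enumerate}
\end{lem}
\begin{proof}
In the notation of Lemma \ref{bidiff},
\[ Qe^\eta\vac=\int_0^1e^{t\eta}\,[Q,\eta]\,e^{(1-t)\eta}\vac\,dt . \]
A term with $s$ commutators contributes only to those $Q_i$ with $i\geq s$. So the first claim follows as in that lemma. The terms with no commutator give the two derivations.

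Consider the terms with one commutator. Those which reorder creation operators have coefficient $\int_0^1(t-\frac12)\,dt=0$. Those which move an annihilation operator to the right have coefficient $\int_0^1(1-t)\,dt=\frac12$. The part of $[Q,b_u(z)_+(x)]$ which contains an annihilation operator is the regular part in $x$ of
\[ ([u,c_+]\,|\,b_-)-([u,b_+]\,|\,c_-), \]
with all fields taken at $(x,z)$. For $c_u$ it is the regular part of $([u,c_+]\,|\,c_-)$. This proves (i).

For $\Psi=b$ or $c$, the commutator of $\Psi_-(x,z)$ with $b_v(z')_+(x')$ has creation part
\[ -\frac1{x-x'}\Big[v,\frac{\Psi_+(x',z)-\Psi_+(x',z')}{z-z'}\Big],\qquad |x|>|x'|. \]
Its scalar part and its annihilation part contribute only to $Q_i$ with $i\geq2$. The regular part of $\Psi_+(x)/(x-x')$ is $(\Psi_+(x)-\Psi_+(x'))/(x-x')$. Setting $x=x'=0$ and $z'=z$ gives (ii).
\end{proof}

\begin{rem}
For example, $Q_1\frac12(b|b)=(\hv\del_z-\varphi)(b|c_x)-\hv\del_x(b|c_z)$. This is the twisted derivative found for the quadratic density in \cite{LVY2}.
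\end{rem}

\subsection{Functionals}\label{sec: fun}
Let $\FF$ be a commutative $\CC$-algebra, and fix $\nu\in\FF$ and $p\in\g\otimes\FF$. A \emph{density at $p$}, of given ghost number and $x$-degree, is a formal power series in $\beta:=b-p$ and its derivatives, each homogeneous part of which lies in $\C\otimes\FF$. The space of \emph{functionals} $\F_p$ is the quotient of the space of densities by the images of $\del_x$ and
\[ D=\del_z-\nu\varphi(z). \]
We write $\int$ for the quotient map. In the two-point version we expand $b(z)$ and $b(w)$ about two elements $p$ and $p'$, and we also divide by the image of $D':=\del_w-\nu'\varphi(w)$. The $Q_i$ act on $\F_p$, and $Q$ acts on formal sums $\sum_{i\geq0}G_i$ with $G_i$ of $x$-degree $i$.

In the one-point version, integration by parts works as usual.
\begin{itemize}
\item A functional of ghost number one is $\int(\Omega|c)$ for a unique $\Omega$.
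\item A functional $G$ of ghost number zero has variation $\int(\Xi|\delta b)$ for a unique $\Xi$. If $G$ has positive $x$-degree, then
\begin{equation}\label{homotopy}
G=\sum_{j\geq0}\frac1{j+1}\int(\beta|\Xi^{(j)}),
\end{equation}
where $\Xi^{(j)}$ is the part of degree $j$ in $\beta$.
\item A given $\Xi$ arises in this way if and only if its linearization is self-adjoint. This condition is a differential identity in $\Xi$.
\end{itemize}
We call $\Omega$ and $\Xi$ the \emph{variational derivatives}.

\section{Reduction to a Cartan subalgebra}\label{sec: cartan}
Having defined the complex, we study its cohomology near a regular element. Let $y_1,\dots,y_\ell$ be homogeneous generators of the invariant polynomials on $\g$. At a regular element their gradients $\nabla y_r$ form a basis of the centralizer \cite{Kostant}.

\subsection{Slices}
Let $p$ be regular, and let $\Sigma$ be an affine subspace through $p$ complementary to $[\g,p]$. \emph{Restriction to $\Sigma$} means taking $b\in\Sigma$ and $c=\sum_r\tau_r\nabla y_r(b)$, with odd fields $\tau_r$. In the two-point version we choose a slice at each point.

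\begin{lem}\label{slice}
Restriction to $\Sigma$ identifies $H(\F_p,Q_0)$ with the space of functionals of $b\in\Sigma$ and $\tau$.
\end{lem}
\begin{proof}
Write $b=\Ad_g\tilde b$, where $\tilde b\in\Sigma$, $g=e^\mu$, and $\mu$ lies in a fixed complement to the centralizer of $p$. Put $\tilde c=\Ad_g^{-1}c-g^{-1}Q_0g$. Then $Q_0\tilde b=[\tilde c,\tilde b]$ and $Q_0\tilde c=\frac12[\tilde c,\tilde c]$. By transversality, both sides of the first equation vanish. So $\tilde c=\sum\tilde\tau_r\nabla y_r(\tilde b)$, and $Q_0\tilde\tau_r=0$ because the centralizer is abelian.

Now $(\tilde b,\tilde\tau,\mu,Q_0\mu)$ are new coordinates, and restriction sets $\mu=Q_0\mu=0$. The odd derivation $Q_0\mu\mapsto\mu$, extended so as to commute with all derivatives, acts on $\F_p$. Its anticommutator with $Q_0$ is the degree in $\mu$ and $Q_0\mu$. The lemma follows.
\end{proof}

\subsection{The induced differential}
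For the rest of this section, $\FF$ is an algebraically closed field, $p$ is regular semisimple, and $\Sigma=\ft$ is its centralizer. In the two-point version the two Cartan subalgebras may differ. Using the product \eqref{circ} on $\ft$, define the symmetric matrices
\[ U:=(b_z\circ{})-\varphi,\qquad V:=(b_x\circ{}). \]

\begin{prop}\label{Qbar}
There is an odd $R$-linear derivation $\Qb$ of the densities on $\ft$, commuting with all derivatives, such that at each point
\[ \Qb b=Uc_x-Vc_z, \]
and such that $(Q_1G)|_\ft=\Qb(G|_\ft)$ for every $G\in\F_p$ with $Q_0G=0$. On functionals, $\Qb^2=0$.
\end{prop}
\begin{proof}
For a density $A$ on $\ft$, let $\tilde A=A(\tilde b,\tilde c)$, and set $\Qb A:=(Q_1\tilde A)|_\ft$. The fields $\tilde b$ and $\tilde c$ agree with the $\ft$-components of $b$ and $c$, up to terms at least quadratic in the other components. So the failure of the Leibniz rule for $\Qb$ involves only $B(\Psi,\Psi')|_\ft$ with $\Psi$ a $\ft$-component. This vanishes by Lemma \ref{oneloop}(i).

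Choose root vectors with $(e_\alpha|e_{-\alpha})=1$, and let $b_\ft$ be the $\ft$-component of $b$. Up to cubic terms in the other components,
\[ \tilde b=b_\ft+\sum_{\alpha>0}\frac{b_{e_\alpha}b_{e_{-\alpha}}}{\alpha(b_\ft)}\,\alpha . \]
By Lemma \ref{oneloop}(ii),
\[ B(b_{e_{\pm\alpha}},b_{e_{\mp\alpha}})\big|_\ft=\alpha(b_z)\alpha(c_x)-\alpha(b_x)\alpha(c_z). \]
This gives the formula for $\Qb b$.

If $Q_0G=0$, then $G$ differs from $\widetilde{G|_\ft}$ by a $Q_0$-coboundary, by Lemma \ref{slice}. Such coboundaries restrict to zero. The remaining claims now follow from the relations $Q_1Q_0=-Q_0Q_1$ and $Q_1^2=-Q_0Q_2-Q_2Q_0$.
\end{proof}

Note that $\del_xU=\del_zV$. So if $F$ is a one-point functional on $\ft$ of ghost number zero, with variational derivative $\xi$, then
\begin{equation}\label{K}
\Qb F=-\int(K\xi|c),\qquad K:=U\del_x-VD .
\end{equation}

\subsection{Vanishing of cohomology}
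The term of $\Qb$ of lowest degree in $\beta$ and $c$ is the derivation
\[ \Qb^{\,\mathrm{lin}}:\quad\beta\mapsto-\varphi c_x,\qquad c\mapsto0 . \]
Indeed $\Qb c$ has ghost number two, so it is at least quadratic. Thus the leading term is due entirely to the connection. The next lemma is a version of the vanishing of the Poisson cohomology of the operator $\del_x$; cf.\ \cite{Getzler}.

\begin{lem}\label{vanish}$ $
\begin{enumerate}[(i)]
\item $\Qb$ is injective on functionals of ghost number zero and positive $x$-degree.
\item In the one-point version, adjoin $\varphi^{-1}$ to $R$. Then every $\Qb$-closed functional of ghost number one and positive $x$-degree is $\Qb$-exact.
\end{enumerate}
\end{lem}
\begin{proof}
The filtration by degree is complete, so it is enough to prove both statements for $\Qb^{\,\mathrm{lin}}$. Polarize a functional of degree $j+1$, so that it becomes multilinear in slots $0,\dots,j$. Let $\pi_s$ denote $\del_x$ acting in slot $s$. The multilinear functionals form a free module over
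\[ \FF[\pi_0,\dots,\pi_j]/(\pi_0+\dots+\pi_j). \]
In positive $x$-degree we may therefore assume $j\geq1$. Then each $\pi_s$ acts injectively.

(i) Suppose that slot $0$ sits at the point $z$. Integrate by parts to remove all $z$-derivatives from this slot. In this normal form, the substitution of $-\varphi c_x$ in slot $0$ is multiplication by $-\varphi(z)\pi_0$, which is injective.

(ii) Use $-\varphi c$ as the new ghost, and put it in slot $0$. A functional $\omega$ is then symmetric in the slots $1,\dots,j$. It is closed if and only if $\pi_1\omega$ is symmetric in the slots $0$ and $1$. In that case $\pi_0$ divides $\omega$. For $j\geq2$ this is because $\pi_0$ and $\pi_1$ are coprime, and for $j=1$ it is because the $x$-degree is positive. Write $\omega=\pi_0F$. Then $\pi_0\pi_1F$, and hence $F$, is symmetric in the slots $0$ and $1$. So $F$ is totally symmetric, and a multiple of it is a primitive of $\omega$.
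\end{proof}

\begin{cor}\label{unique}
Let $G=\sum_{i\geq0}G_i$, with $G_i\in\F_p$ of ghost number zero. If $QG=0$ and $G_0=0$, then $G=0$.
\end{cor}
\begin{proof}
Suppose $G_i$ is the first nonzero term. Then $Q_0G_i=0$ and $Q_1G_i=-Q_0G_{i+1}$. So $\Qb(G_i|_\ft)=0$, and $G_i|_\ft=0$ by Lemma \ref{vanish}(i). Now Lemma \ref{slice} gives $G_i=0$, a contradiction.
\end{proof}

\section{Cocycles from twisted periods}\label{sec: exist}
The element $\Lambda$ need be neither regular nor semisimple, and we do not want denominators in $\varphi$. So the main task in constructing cocycles at $\Lambda$ is to show that the primitives supplied by \S\ref{sec: cartan} have no poles. In this section there is one point, and $\nu\in\KK$ vanishes at $k=\infty$.

\subsection{Coefficient rings}\label{sec: rings}
Define
\[ \R:=\KK[[y-y(\Lambda)]],\qquad \O:=\R\otimes_{\CC[y]}\CC[\g]. \]
The ring $\R$ is flat over $\CC[y]$. The ring $\CC[\g]$ is free over $\CC[y]$, with geometrically integral generic fibre \cite{Kostant}, so $\O$ is a Noetherian domain. By Krull's theorem, $\O$ embeds in $\KK[[b-s]]$ for every $s\in\g$ with $y(s)=y(\Lambda)$. Let $\Z$ be the ring of polynomials over $\R$ in the $\varphi^{(l)}$ and the derivatives of the $y_r$.

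Call a density \emph{balanced} if its $x$-degree equals its $z$-degree. It is then polynomial in every variable except $b$ itself. We work with balanced functionals at $\Lambda$ over $\KK$, so the coefficients lie in $\KK[[b-\Lambda]]$. Call such a functional \emph{tame} if its variational derivative has coefficients in $\O$.

To apply \S\ref{sec: cartan} we move to the generic point. Let $\FF$ be an algebraic closure of the fraction field of $\KK[[b-\Lambda]]$, and let $p\in\g\otimes\FF$ be the tautological element. It is regular semisimple. Taylor's formula defines an injective homomorphism
\[ \KK[[b-\Lambda]]\longrightarrow\FF[[\beta]],\qquad F(b)\longmapsto F(p+\beta), \]
which commutes with differential operators. We call it \emph{re-expansion at $p$}, and we understand $G|_\ft$ in this sense. Since functionals are determined by their variational derivatives, Corollary \ref{unique} holds for balanced functionals at $\Lambda$.

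The $Q_i$ send tame functionals of ghost number zero to tame functionals. Indeed, by \eqref{homotopy} the re-expansion of a tame functional has coefficients in the subring $\O\subset\FF$, apart from a constant term. The $Q_i$ kill constants and preserve this property.

\subsection{Twisted periods}
Choose $\h$ to contain $\Lambda_s$. We need two facts about the product \eqref{circ}. First, $b\circ v=\hv v$. Second, the operators $(u\circ{})$ commute with each other; these are the WDVV equations for root systems \cite{MG}. In terms of the closed matrix-valued one-form $A:=(db\circ{})$, the second fact says that $A\wedge A=0$.

\begin{lem}\label{period}
For each $a\in\zz$ there is a $P_a\in\R$ whose expansion on $\h$ about $\Lambda_s$ obeys \eqref{tp} and $\nabla P_a(\Lambda_s)=a$. It is homogeneous in $b$ of degree $1+\nu\hv$. At $k=\infty$ this expansion is $(a|b)$.
\end{lem}
\begin{proof}
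Let $\epsilon$ be the Euler vector field on $\h$ centred at $\Lambda_s$. The matrix $A(\epsilon)$ is regular at $\Lambda_s$; call its value there $A_0$. For each integer $j\geq1$, the matrix $j-\nu A_0$ is invertible over $\KK$. So the equation $\epsilon\,\xi=\nu A(\epsilon)\xi$ has a unique power series solution $\xi$ with constant term $a$. Here we use that $\alpha(a)=0$ whenever $\alpha(\Lambda_s)=0$.

Put $\varrho=d\xi-\nu A\xi$. Then $\varrho(\epsilon)=0$ and $d\varrho=\nu A\wedge\varrho$, so $\mathrm{Lie}_\epsilon\varrho=\nu A(\epsilon)\varrho$. All homogeneous components of $\varrho$ have positive degree. So a lowest nonzero one would be killed by some $j-\nu A_0$, and hence $\varrho=0$.

The function $P_a:=(b|\xi)/(1+\nu\hv)$ now has gradient $\xi$ and the stated degree. By the uniqueness of $\xi$, it is invariant under the stabilizer of $\Lambda_s$ in the Weyl group. So it lies in $\R$.
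\end{proof}

For $\xi=\nabla P_a$, equation \eqref{tp} says that $\del_x\xi=\nu V\xi$ and $D\xi=\nu U\xi$. Therefore $K\xi=\nu[U,V]\xi=0$. By \eqref{K},
\begin{equation}\label{first}
\Qb\int P_a=0 .
\end{equation}

\subsection{Regularity of $Q_0$-primitives}
The next lemma is a two-variable relative, in low degree, of the cohomology calculation in \cite{FT}.

\begin{lem}\label{reg0}
Let $\omega=\int(\Omega|c)$ be tame, of $x$-degree $i\geq1$, and suppose that $Q_0\omega=0$.
\begin{enumerate}[(i)]
\item The densities $X_r:=(\nabla y_r|\Omega)$ lie in $\Z$.
\item If $\omega|_\ft=0$, then $\omega=Q_0G$ for a tame functional $G$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathbf G$ be the adjoint group and let $\Sigma$ be the Kostant slice. By \cite{Kostant}, the map $y:\Sigma\to\CC^\ell$ is an isomorphism. Moreover the action map $\mathbf G\times\Sigma\to\g$ is smooth, it has connected fibres, and its image has complement of codimension at least two. Let $\Jet$ denote jets of order $2i$ in $(x,z)$. The map
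\[ \varpi:\Jet\mathbf G\times\Jet\Sigma\longrightarrow\Jet\g \]
has the same three properties. So $\varpi^*$ identifies $\CC[\Jet\g]$ with the joint kernel of finitely many vector fields tangent to the fibres. These vector fields are $\CC[y]$-linear. By flatness, the statement remains true after tensoring with $\R$.

(i) For an even field $c$, let $\delta_c$ be the derivation $b\mapsto[c,b]$. The equation $Q_0\omega=0$ reads
\[ \int(\delta_{c_1}\Omega|c_2)-(\delta_{c_2}\Omega|c_1)+(\Omega|[c_1,c_2])=0 . \]
Substitute $c_2=\tau\nabla y_r(b)$, with $\tau$ a new scalar field. Then $\delta_{c_2}b=0$ and $[c_1,c_2]=\tau\,\delta_{c_1}\nabla y_r$. We get $\int\tau\,\delta_{c_1}X_r=0$, so $X_r$ is invariant. Hence $\varpi^*X_r$ depends only on the factor $\Jet\Sigma$, which means that $X_r\in\Z$.

(ii) Restriction to $\ft$ is injective on $\Z$, so all the $X_r$ vanish. This says that $\omega$ restricts to zero on $\Sigma$. Expand $\Omega$ about the point $s_0\in\Sigma$ with $y(s_0)=y(\Lambda)$. By Lemma \ref{slice}, there is a balanced $G\in\F_{s_0}$ with $Q_0G=\omega$ and $G|_\Sigma=0$. Its variational derivative $\Xi$ obeys
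\begin{equation}\label{Xi}
[b,\Xi]=\Omega,\qquad \delta_c\Xi-[c,\Xi]=\frac{\delta}{\delta b}\int(\Omega|c).
\end{equation}
We claim that $\Xi$ has coefficients in $\O$.

On $\Jet\Sigma$, the vector $\Xi$ is orthogonal to the tangent space of $\Sigma$. For every $s\in\Sigma$, the operator $\ad s$ is injective on such vectors, so it has a left inverse which is polynomial in $s$. The first equation in \eqref{Xi} then shows that $\Xi|_{\Jet\Sigma}$ has coefficients in $\R$.

The Lie algebra $\Jet\g$ acts on $\g$-valued densities. Those with coefficients in $\O$ form a union of finite-dimensional representations of $\Jet\mathbf G$, since the action is $\R$-linear. By the second equation in \eqref{Xi}, the Lie algebra maps $\Xi$ into one such representation $M$. The action on $\CC\Xi+M$ integrates to $\Jet\mathbf G$, because $\g$ is semisimple and the nilradical acts nilpotently. So
\[ (g,s)\longmapsto\Ad_g\big((g^{-1}\cdot\Xi)(s)\big) \]
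is a function on $\Jet\mathbf G\times\Jet\Sigma$ with coefficients in $\R$. Its expansion about $(1,s_0)$ is $\varpi^*\Xi$. It is therefore killed by the vector fields tangent to the fibres, and the claim follows.

The first equation in \eqref{Xi} and the self-adjointness condition now hold over $\O$. So the expansion of $\Xi$ about $\Lambda$ is the variational derivative of the required functional.
\end{proof}

\subsection{Regularity of $\Qb$-primitives}
\begin{lem}\label{reg1}
Let $\omega$ be as in Lemma \ref{reg0}, with $i\geq2$, and suppose that $\Qb(\omega|_\ft)=0$. Then $\omega|_\ft=\Qb(F|_\ft)$ for a balanced functional $F$ of $x$-degree $i-1$ with density in $\Z$.
\end{lem}
\begin{proof}
Lemma \ref{vanish}(ii) gives a primitive which is a formal series on $\ft$ and involves $\varphi^{-1}$. Write its variational derivative as $\sum_s\xi_s\nabla y_s$, so that $\xi_s$ is the variational derivative with respect to $y_s$. It is enough to show that $\xi_s\in\Z$. For then \eqref{homotopy}, in the variables $y-y(\Lambda)$, gives $F$.

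\emph{Step 1: the equation for $\xi=(\xi_s)$.} Pairing \eqref{K} with the $\nabla y_r$, we get
\begin{equation}\label{Kt}
(\tilde U\del_x-\tilde VD+\tilde W)\,\xi=-X,
\end{equation}
where
\begin{gather*}
\tilde U_{rs}=(\nabla y_r|U\nabla y_s),\qquad \tilde V_{rs}=(\nabla y_r|V\nabla y_s),\\
\tilde W_{rs}=(\nabla y_r|U\del_x\nabla y_s-V\del_z\nabla y_s).
\end{gather*}
Each $\alpha(\nabla y_r)/\alpha(b)$ is a polynomial. So these entries are built from $\varphi$ and from Weyl-invariant polynomial differential forms, evaluated on $b_x$ and $b_z$. By Solomon's theorem \cite{Solomon}, such forms are polynomial forms in $y$. Thus $\tilde U$ is polynomial in $y,y_z,\varphi$. The matrices $\tilde V$ and $\tilde W$ are polynomial in these variables and linear in $y_x$.

\emph{Step 2: $\xi$ has entries in $\Z[1/\det\tilde U]$.} The matrix $\tilde U$ is invertible as a formal series, since its constant term is $-\varphi\,(\nabla y_r|\nabla y_s)(p)$. Let $\xi^{[j]}$ be the part of $\xi$ of degree $j$ in those derivatives of $y$ which carry at least one $\del_x$. Only $1\leq j\leq i-1$ occur. Write $\del_x=\del'+\del''$, where $\del'$ acts on these variables and $\del''$ acts on the others. Then \eqref{Kt} gives
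\[ \del'\xi^{[j]}=-\tilde U^{-1}\Big(X^{[j]}+(\tilde U\del''-\tilde VD+\tilde W)\,\xi^{[j-1]}\Big). \]
For $j\geq1$ the operator $\del'$ is injective. It has a graded left inverse which is linear over the other variables. The claim follows by induction on $j$.

\emph{Step 3: every irreducible factor of $\det\tilde U$ involves $\varphi$.} Up to a constant,
\[ \delta:=\det(\nabla y_r|\nabla y_s)=\prod_O\delta_O . \]
Here $O$ runs over the Weyl orbits of roots, and $\delta_O=\prod_{\alpha\in O}\alpha$ is irreducible in $\CC[y]$. Let $l_O$ be the square length of the roots in $O$. Computing the trace of $(b_z\circ{})$, we find
\[ \det\tilde U=\delta\det U=(-\varphi)^\ell\,\delta+(-\varphi)^{\ell-1}\,\delta\sum_O\frac{l_O}2\,\frac{\del_z\delta_O}{\delta_O}+\dotsb. \]
The two coefficients shown are coprime, which proves the claim.

\emph{Step 4: there are no poles.} Let $\Theta$ be the product of the distinct irreducible factors of $\det\tilde U$, and set
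\[ N:=\tilde U\,\del_x\Theta-\tilde V\,\del_z\Theta . \]
The variable $\varphi'$ occurs in $N$ only through $\del_z\Theta$. The coefficient of $(\varphi')^\ell$ in $\det N$ is
\[ (-\del\Theta/\del\varphi)^\ell\det\tilde V . \]
Now $\det\tilde V$ is independent of $\varphi$, and it is nonzero, as one sees by taking $b_x=b$. By Step 3, the displayed coefficient is coprime to $\Theta$. So $\det N$ is not a zero divisor modulo $\Theta$. By flatness, the same is true in $\Z$.

Suppose that $\xi=\Theta^{-t}\hat\xi$, with $t\geq1$ and $\hat\xi\in\Z^\ell$. The most singular term of \eqref{Kt} gives $N\hat\xi\equiv0$ modulo $\Theta$. So $\Theta$ divides $\hat\xi$, and we can lower $t$. Hence $\xi\in\Z^\ell$.
\end{proof}

\subsection{Existence}
Let $\E$ be the sum of the $x$-degree and the Euler operator in $b$ and its derivatives. Both $\E$ and the adjoint action of $\g$ commute with $Q$.

\begin{thm}\label{exist}
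For each $a\in\zz$ there is a unique series $S=\sum_{i\geq0}S_i$ of balanced functionals at $\Lambda$, of ghost number zero and defined over $\KK$, such that
\[ S_0=\int P_a\qquad\text{and}\qquad QS=0 . \]
It is $\g$-invariant, and $\E S=(1+\nu\hv)S$.
\end{thm}
\begin{proof}
Suppose we have tame $S_0,\dots,S_{i-1}$ such that
\[ Q(S_0+\dots+S_{i-1})=\omega_i+\omega_{i+1}+\dotsb, \]
with $\omega_j$ of $x$-degree $j$. For $i=1$ this holds because $P_a$ is invariant. The functional $\omega_i$ is tame. From $Q^2=0$ we get $Q_0\omega_i=0$ and $Q_1\omega_i=-Q_0\omega_{i+1}$. So $\Qb(\omega_i|_\ft)=0$.

If $i=1$, then $\omega_1|_\ft=0$ by \eqref{first}. If $i\geq2$, replace $S_{i-1}$ by $S_{i-1}-F$, with $F$ as in Lemma \ref{reg1}. Since $Q_0F=0$, this preserves the hypothesis, and afterwards $\omega_i|_\ft=0$. In both cases Lemma \ref{reg0} provides a tame $S_i$ with $Q_0S_i=-\omega_i$.

Each term is modified at most once, so the process defines $S$. Corollary \ref{unique} gives uniqueness. Applied to $u\cdot S$, for $u\in\g$, and to $(\E-1-\nu\hv)S$, it also gives the last two claims.
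\end{proof}

Let $\Xi_i$ be the variational derivative of $S_i$. If $\nu\neq0$, Euler's identity shows that $S$ is represented over $\CC(k)$ by the density
\begin{equation}\label{density}
\dens:=P_a+\sum_{i\geq1}\frac{(b|\Xi_i)}{1+\nu\hv-i}.
\end{equation}
This density is itself $\g$-invariant, and $\E\dens=(1+\nu\hv)\dens$. So its coefficients lie in the $\CC(k)$-span, which we call $\O'$, of the joint eigenvectors of the Euler operator and of $\sh$ in $\KK[[b-\Lambda]]$. The ring $\O'$ contains the polynomials and is stable under differentiation.

\section{The integrals of motion}\label{sec: iom}
We can now give the connection its value and return to the W-algebra. Fix $n$ and $a\in\zz_n$. Let $\nu=\nu_n$ be as in \eqref{nu}, and let $\dens$ be as in \eqref{density}. Until \S\ref{sec: limit} we allow coefficients in $\CC(k)$.

\subsection{Evaluation}
By condition (a) of \S\ref{sec: main}, the ideal $\g_{\geq1}$ kills the $\g_{>0}$-module generated by $E$. So $\g_{1/2}$ acts on this module by commuting operators. The polynomial
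\[ E^\phi:=e^{\ad\phi}E \]
therefore depends on $\phi$ only modulo the centralizer of $E$. That centralizer is coisotropic, so the components of $\phi$ which occur have vanishing $\lambda$-brackets. By \eqref{brst}, $\sd E^\phi=[\gamma,E^\phi]$.

\begin{lem}\label{evlem}
The assignment
\[ \ev:\qquad b(z)\mapsto\frac Jz+E^\phi,\qquad c(z)\mapsto\gamma,\qquad \varphi(z)\mapsto\frac kz, \]
together with its derivatives, defines a homomorphism of vertex algebras with $\ev Q=\sd\ev$. On symbols it acts by substitution. The same is true in the two-point version.
\end{lem}
\begin{proof}
The images lie in the tensor product of the affine vertex algebra with a commutative one, so symmetrization commutes with the substitution. The fields $E^\phi$ and $\gamma$ are independent of $z$, so they drop out of both sides of \eqref{ope}. What remains is the $\lambda$-bracket of $J$. Finally, \eqref{Qdef} is mapped to \eqref{brst}.
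\end{proof}

At $z=1$ and $q=\phi=0$ we have $\ev b=\Lambda$. So $\ev$ extends to series of densities with coefficients in $\KK[[b-\Lambda]]$, and takes values in $\widehat C[[z-1]]$. By Lemmas \ref{bidiff} and \ref{oneloop}, it still respects the differentials and the zeroth products. We read $z^\alpha$, for $\alpha\in\KK$, as a power series in $z-1$. Then
\begin{equation}\label{functor}
z^{-\nu k}\ev(DA)=\del_z\big(z^{-\nu k}\ev A\big).
\end{equation}
This is the counterpart of the functoriality of the coinvariant map in \cite{Young}.

\subsection{Residues}
Put $\zeta=z^{1/m}$. The conformal weights of $J$ and $\phi$ are such that
\[ \zeta^{-L}J=\zeta^{-1}\Ad(\zeta^{-\sh})\,J,\qquad \zeta^{-L}E^\phi=\zeta^{-1}\Ad(\zeta^{-\sh})\,zE^\phi . \]
Consequently
\begin{equation}\label{scale}
\ev(\del_x^i\del_z^lb)=z^{-l-1}\zeta^{i+1}\Ad(\zeta^{\sh})\,\zeta^{-L}\Big(\ev(\del_x^i\del_z^lb)\big|_{z=1}\Big).
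\end{equation}
So if $A$ has coefficients in $\O'$, then the coefficient of each monomial in $\ev A$ is a finite linear combination of powers $z^\alpha$. These powers are linearly independent. Let $\res$ denote the coefficient of $z^{-1}$. It vanishes on $z$-derivatives.

Suppose in addition that $A$ is balanced, $\sh$-invariant and of ghost number zero, and that $\E A=(1+\nu\hv)A$. Let $A_\Delta$ be the part of conformal weight $\Delta$ in $\ev A|_{z=1}$. By \eqref{scale}, it appears in $\ev A$ with the factor $z^{-1-\nu\hv}\zeta^{1+\nu\hv-\Delta}$. With the choice \eqref{nu}, this says that
\begin{equation}\label{resonance}
z^{-\nu k}\ev A=\sum_\Delta z^{-1+(n+1-\Delta)/m}A_\Delta .
\end{equation}
We define
\[ I_{n,a}:=\int\res\big(z^{-\nu k}\ev\dens\big). \]
By \eqref{resonance}, it has conformal weight $n+1$.

\begin{prop}\label{closed}
$\sd I_{n,a}=0$.
\end{prop}
\begin{proof}
The variational derivative of $Q\dens$ with respect to $c$ vanishes. Integration by parts therefore gives
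\begin{equation}\label{descent}
Q\dens=DA+\del_xA',
\end{equation}
where $A$ and $A'$ have coefficients in $\O'$. Now apply Lemma \ref{evlem} and \eqref{functor}, and take the residue.
\end{proof}

\subsection{Commutativity}
\begin{prop}\label{commute}
$[I_{n,a},I_{n',a'}]=0$.
\end{prop}
\begin{proof}
Let $\dens'$ and $\nu'=\nu_{n'}$ belong to $(n',a')$. In the two-point version, consider
\[ G=\sum_iG_i:=\dens(z)_{(0)}\dens'(w). \]
The operators $Q$, $\del_z$ and $\del_w$ are derivations. So \eqref{descent} shows that $QG$ lies in the sum of the images of $D$, $D'$ and $\del_x$. By Lemma \ref{bidiff},
\[ G_0=-\frac{\big([\nabla P_a(b(z)),\nabla P_{a'}(b(w))]\,\big|\,b(z)-b(w)\big)}{z-w}. \]
This is zero, because the gradient of an invariant function commutes with its argument. Re-expand at the generic point of $\KK[[b(z)-\Lambda,b(w)-\Lambda]]$, as in \S\ref{sec: rings}. By Corollary \ref{unique}, each $G_i$ becomes the zero functional.

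We must find primitives with coefficients in $\O'\otimes\O'$. Filter the densities by their degree in the two undifferentiated variables $\varphi(z)$ and $\varphi(w)$. The commuting operators $D$ and $D'$ have leading terms $-\nu\varphi(z)$ and $-\nu'\varphi(w)$, and $\nu\nu'\neq0$. So every density is uniquely a sum
\[ \sum_{s,t\geq0}D^sD'^tA^{st}, \]
with the $A^{st}$ free of these two variables. This decomposition preserves the coefficient ring, and it commutes with $\del_x$ and with re-expansion.

It follows that the re-expansion of $G_i^{00}$ lies in the image of $\del_x$. Regard $\del_z^lb(z)$ and $\del_w^lb(w)$, for $l\geq0$, as independent functions of $x$. All the variational derivatives of $G_i^{00}$ with respect to them vanish, since they do so after re-expansion. But $G_i^{00}$ is homogeneous in these functions, of degree
\[ 1+(\nu+\nu')\hv-i\neq0 . \]
By Euler's identity, it is the $x$-derivative of a density with coefficients in $\O'\otimes\O'$. Thus
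\[ G=DA_1+D'A_2+\del_xA_3, \]
with all three $A_j$ of this kind.

Apply $z^{-\nu k}w^{-\nu'k}\ev$ to this equation. The coefficient of each monomial is a finite linear combination of terms $z^\alpha w^{\alpha'}(z-w)^{-s}$. Expand these in powers of $w/z$ and take the coefficient of $z^{-1}w^{-1}$. By \eqref{functor}, the terms in $A_1$ and $A_2$ drop out. On the left we get the zeroth product of the densities of $I_{n,a}$ and $I_{n',a'}$, and on the right we get a translate.
\end{proof}

\subsection{The classical limit}\label{sec: limit}
\begin{prop}\label{limit}
$I_{n,a}$ lies in $\widehat C/\del\widehat C$; that is, it has a density with coefficients in $\KK$. At $k=\infty$, its restriction to the slice is $\bar I_{n,a}$.
\end{prop}
\begin{proof}
Let $\Xi=\sum_{i\geq0}\Xi_i$. Integration by parts gives $\delta\dens=(\Xi|\delta b)$ modulo the images of $D$ and $\del_x$, with primitives having coefficients in $\O'$. Use \eqref{functor} and \eqref{resonance}, giving each variation the weight of its field. We find that the variation of $I_{n,a}$ is the part of weight $n+1$ in
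\begin{equation}\label{variation}
\int\big(\ev\Xi|_{z=1}\,\big|\,\delta q+\delta E^\phi\big).
\end{equation}
A monomial of $\Xi_i$ contains $i$ derivatives $\del_x=k^{-1}\del$ and at most $i$ factors $\varphi^{(l)}$, each of which evaluates to a multiple of $k$. So \eqref{variation} has coefficients in $\KK$. As in \eqref{homotopy}, so does $I_{n,a}$. Moreover, the only monomials which survive at $k=\infty$ are those containing $\varphi^i$. These are exactly the ones with no $z$-derivatives.

Let $S^\cl$ be obtained from $S$ by setting $k=\infty$, discarding all monomials with a $z$-derivative, and putting $\varphi=1$. This operation kills the image of $D$, since $\nu$ vanishes at $k=\infty$. So $S^\cl$ is a series of local functionals in $x$ alone. By the previous paragraph, it remains to show that $S^\cl=H_a$ when $b=\Lambda+q$ and $\del_x$ is read as $\del$.

Each commutator in \eqref{ope} adds a $z$-derivative. So the equation $QS=0$ implies that $S^\cl$ is invariant under $\delta b=[c,b]-c_x$. By Lemma \ref{gauge}, $H_a$ is invariant too.

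The terms of $x$-degree zero agree. Indeed, at $k=\infty$ both $P_a$ and $(a|\cdot)$ restrict to invariant functions on $\kk$, and they agree on $\h$ near $\Lambda_s$. By Chevalley's theorem for $\kk$, they agree on $\kk$ near $\Lambda$. In $x$-degree zero the elements $\Lambda+q$ and $\Lambda+\kappa$ are conjugate, so $P_a(\Lambda+q)=(a|\Lambda+\kappa)$.

Suppose that $S^\cl-H_a$ has a first nonzero term $G_i$; then $i\geq1$. We argue as in Corollary \ref{unique}, with no variable $z$, at the generic point of $\CC[[b-\Lambda]]$. The invariance in $x$-degree $i$ says that $Q_0G_i=0$. The invariance in $x$-degree $i+1$, restricted to $\ft$, says that $G_i|_\ft$ is invariant under $\delta b=c_x$. So $G_i|_\ft=0$, as in Lemma \ref{vanish}(i), and then $G_i=0$, as in Lemma \ref{slice}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The module $\widehat C/\del\widehat C$ is a product of free $\KK$-modules. So, given Proposition \ref{limit}, Propositions \ref{closed} and \ref{commute} hold over $\KK$. By Lemma \ref{complete}, the classes of the $I_{n,a}$ define commuting elements of $\W/\del\W$. At $k=\infty$, restriction to the slice kills the coboundaries. So Proposition \ref{limit} gives the classical limits of these elements.
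\end{proof}

\begin{proof}[Proof of Corollary \ref{allk}]
The argument of Lemma \ref{complete} also applies to $C_-$ over $\CC[k]$, with the derivation $T$. It shows that the algebras $\W^k(\g,f)$ are the specializations of a freely generated vertex algebra over $\CC[k]$. In weight $n+1$, its quotient by $T$ is a free $\CC[k]$-module $M_n$ of finite rank.

Intersect $M_n$ with the $\CC(k)$-span of the $I_{n,a}$, $a\in\zz_n$. The result is a direct summand of $M_n$. Its rank is at least the dimension of the span of the $\bar I_{n,a}$. These summands commute with each other, and they keep their ranks under specialization to any $k\in\CC$.
\end{proof}

\subsection{The derivative-free terms}
Discarding all derivatives and restricting to the slice defines a map from $\W/\del\W$ to polynomials in $q\in\g^e$. On $\widehat C$ the same operation kills the coboundaries, because the part of $\sd$ which preserves the $x$-degree is a derivation of the commutative product. So \eqref{density} and \eqref{resonance} give the following.

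\begin{prop}\label{symbol}
The derivative-free part of $I_{n,a}$ is the part of weight $n+1$ in the Taylor series of $P_a(\Lambda+q)$, $q\in\g^e$. Here $P_a$ is the twisted period of Lemma \ref{period} with parameter $\nu_n$.\qed
\end{prop}

\begin{rem}
Two small cases illustrate the value \eqref{nu}.
\begin{enumerate}[(i)]
\item Take $\g=\mathfrak{sl}_2$, $f=0$ and $E$ in the Cartan subalgebra. Then $\nu_n=-n/k$, and $P_a$ is proportional to $(b|b)^{\nu+1/2}$. In terms of the Chevalley currents $J_0,J_\pm$, the derivative-free part of $I_{2,a}$ is proportional to $J_0^3-3kJ_0J_+J_-$. This is the derivative-free part of the weight three generator of the parafermion algebra \cite{DLY}.
\item Take $\g=\mathfrak{sl}_3$, with $e$ the highest root vector and $E=e$. The W-algebra is that of Bershadsky and Polyakov, and $\nu_n=-n/(2k+3)$. Write $q=j\,\mathrm{diag}(1,-2,1)+te+\dotsb$. The derivative-free part of $I_{1,\Lambda}$ is $t-9j^2/(2k+3)$. Up to the factor $k+3$, this is the derivative-free part of the conformal vector of the commutant of the weight one field.
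\end{enumerate}
\end{rem}

\begin{thebibliography}{BGKWWY}

\bibitem[AKM]{AKM} T.~Arakawa, T.~Kuwabara and F.~Malikov, \emph{Localization of affine W-algebras}, Comm. Math. Phys. \textbf{335} (2015).

\bibitem[AY]{AY} T.~Arakawa and W.~Yan, \emph{Polynomial twisted periods and affine vertex algebras}, arXiv:2611.20659.

\bibitem[BGKWWY]{BGKWWY} K.~Budzik, D.~Gaiotto, J.~Kulp, B.~R.~Williams, J.~Wu and M.~Yu, \emph{Semi-chiral operators in 4d $\mathcal N=1$ gauge theories}, arXiv:2306.01039.

\bibitem[dGHM]{dGHM} M.~de Groot, T.~Hollowood and J.~L.~Miramontes, \emph{Generalized Drinfel'd--Sokolov hierarchies}, Comm. Math. Phys. \textbf{145} (1992).

\bibitem[DF]{DF} F.~Delduc and L.~Feh\'er, \emph{Regular conjugacy classes in the Weyl group and integrable hierarchies}, J. Phys. A \textbf{28} (1995).

\bibitem[DJKV]{DJKV} A.~De Sole, M.~Jibladze, V.~G.~Kac and D.~Valeri, \emph{Integrability of classical affine W-algebras}, Transform. Groups \textbf{26} (2021).

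\bibitem[DKV]{DKV} A.~De Sole, V.~G.~Kac and D.~Valeri, \emph{Classical W-algebras and generalized Drinfeld--Sokolov bi-Hamiltonian systems within the theory of Poisson vertex algebras}, Comm. Math. Phys. \textbf{323} (2013).

\bibitem[DLY]{DLY} C.~Dong, C.~H.~Lam and H.~Yamada, \emph{W-algebras related to parafermion algebras}, J. Algebra \textbf{322} (2009).

\bibitem[DS]{DS} V.~Drinfeld and V.~Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. \textbf{30} (1985).

\bibitem[Du]{Dub} B.~Dubrovin, \emph{On almost duality for Frobenius manifolds}, Amer. Math. Soc. Transl. Ser.~2 \textbf{212} (2004).

\bibitem[FF1]{FFIoM} B.~Feigin and E.~Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math. \textbf{1620}, Springer, 1996.

\bibitem[FF2]{FFsol} B.~Feigin and E.~Frenkel, \emph{Quantization of soliton systems and Langlands duality}, arXiv:0705.2486.

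\bibitem[FS]{FS} M.~Feigin and A.~Silantyev, \emph{Singular polynomials from orbit spaces}, arXiv:1110.1946.

\bibitem[FT]{FT} E.~Frenkel and C.~Teleman, \emph{Self-extensions of Verma modules and differential forms on opers}, Compos. Math. \textbf{142} (2006).

\bibitem[FY]{FY} T.~Franzini and C.~Young, \emph{Quartic Hamiltonians, and higher Hamiltonians at next-to-leading order, for the affine $\mathfrak{sl}_2$ Gaudin model}, arXiv:2205.15815.

\bibitem[Ge]{Getzler} E.~Getzler, \emph{A Darboux theorem for Hamiltonian operators in the formal calculus of variations}, Duke Math. J. \textbf{111} (2002).

\bibitem[Ko]{Kostant} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963).

\bibitem[KRW]{KRW} V.~G.~Kac, S.-S.~Roan and M.~Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. \textbf{241} (2003).

\bibitem[KW]{KW} V.~G.~Kac and M.~Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004).

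\bibitem[LVY1]{LVY} S.~Lacroix, B.~Vicedo and C.~Young, \emph{Affine Gaudin models and hypergeometric functions on affine opers}, arXiv:1804.01480.

\bibitem[LVY2]{LVY2} S.~Lacroix, B.~Vicedo and C.~Young, \emph{Cubic hypergeometric integrals of motion in affine Gaudin models}, arXiv:1804.06751.

\bibitem[MG]{MG} R.~Martini and P.~K.~H.~Gragert, \emph{Solutions of WDVV equations in Seiberg--Witten theory from root systems}, arXiv:hep-th/9901166.

\bibitem[So]{Solomon} L.~Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. \textbf{22} (1963).

\bibitem[Y]{Young} C.~Young, \emph{Affine opers and conformal affine Toda}, arXiv preprint, March 2020.

\end{thebibliography}
\end{document}
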